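# CHAOTIC ORBITS AND REGULAR EIGENSTATES OF THE LINEAR BARYON

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the linear baryon, three equal masses on a line bound by strings of constant tension, has both chaotic orbits and invariant tori, and that its exact eigenstates follow the tori at all high energies. In each of the six symmetry classes, a positive fraction of all eigenstates have overlap bounded away from zero with a state on a single torus. Their energies obey a quantization rule with an error smaller than any inverse power of the energy. The system is therefore not quantum ergodic. No parameter is varied and no numerical input is used.

## I. INTRODUCTION

Three quarks on a line, tied by strings of constant tension, move like one particle in a hexagonal pit. Bukta, Karl and Nickel [1] computed the lowest 48 totally symmetric states of this system. They found that the probability distributions resemble classical orbits, and they left the other five symmetry classes open. We ask whether the resemblance holds for exact eigenstates throughout the spectrum, as Percival's picture of a regular spectrum [6] suggests.

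The classical system is a gravitational wedge billiard of half-angle $\pi/6$. Its mixture of regular and chaotic motion is well documented numerically [2,3]. Hyperbolicity has been proved for half-angles above $\pi/4$ [4], and linearly stable orbits are known in the related system of falling balls [5].

On the quantum side, a KAM torus carries very accurate approximate eigenfunctions [7–11]. These need not resemble any true eigenfunction, since each might be shared among many nearly degenerate levels. The strongest published results we know that exclude this for KAM systems are those of Gomes [13] and of Gomes and Hassell [14]. Like the work on the stadium [12,15], they separate the levels by varying a parameter. They hold for almost every value of that parameter and do not decide any given system. The linear baryon has no parameter, because mass, tension and $\hbar$ can all be scaled away. Its potential is also not smooth.

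We obtain the conclusion of [14] for this one system, in every symmetry class. The levels are separated by arithmetic instead. We find orbits whose return maps approach a cubic map with rational coefficients, and show 3-adically that the normal form of that map is transcendental. The determinant method of Bombieri and Pila [16] then shows that torus levels rarely come close to one another.

Section II treats the classical orbits, section III the torus states and their levels, and section IV the exact eigenstates.

## II. SYSTEM DESCRIPTION AND CLASSICAL ORBITS

### IIA. The hexagonal pit and the result

In Jacobi coordinates, with $\hbar=1$,

$$H=\tfrac12(p_\rho^2+p_\lambda^2)+V,\qquad V=\tfrac12\left(|\rho|+\max(|\rho|,\sqrt3|\lambda|)\right).\qquad[2.1]$$

The potential of [1] is $\sqrt2\,V$, which multiplies all energies by $2^{1/3}$.

The symmetry group has order 12. Its mirror lines are the grooves of the pit, where two quarks meet, and the ridges halfway between them. They cut the plane into twelve sectors, on each of which $V$ is linear.

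A symmetry class is an irreducible representation $\sigma$, of dimension one or two. Its states are vector functions with $\psi(gq)=\sigma(g)\psi(q)$. Equivalently, they are functions on one sector $\Omega$ which satisfy

$$(1-\sigma(r))\psi=0,\qquad(1+\sigma(r))\partial_\nu\psi=0\qquad[2.2]$$

on the wall with reflection $r$.

Since $V$ is homogeneous, every state can be rescaled to one fixed classical energy. By a *limit distribution* we mean a weak limit of the rescaled Wigner functions of a sequence of eigenstates. A class is *quantum ergodic* if a subsequence of density one has the microcanonical limit. We count a torus together with its symmetric images as one torus.

**Theorem.** *For every sufficiently large even $j$ there is a stable periodic orbit $\gamma_j$, on which two quarks cross $j$ times during each excursion of the third, with the following properties.*

*(i) Near $\gamma_j$ there is a horseshoe. There is also a family of invariant tori $\Lambda_I$, labelled by a closed set $\mathcal C$ of positive measure.*

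*(ii) Each symmetry class contains normalized states $U_k$, labelled by pairs of integers $k=(m,n)$ and concentrated on these tori, with $\|(H-E_k)U_k\|=O(E_k^{-\infty})$. Here $E_k$ is given by [3.3]. There is $b>0$ such that, in any orthonormal eigenbasis of the class, the eigenstates $\psi$ satisfying*

$$|\langle\psi,U_k\rangle|^2\ge b\quad\text{for some }k$$

*have positive lower density. Their energies are $E_k+O(E_k^{-\infty})$.*

*(iii) Every limit distribution of these eigenstates gives mass at least $b$ to a single torus. For almost every $I\in\mathcal C$, some limit distribution of the class gives positive mass to $\Lambda_I$. In particular, no class is quantum ergodic.*

### IIB. Quark–diquark orbits

Put $\varepsilon=1/j$ and work at the energy $E_*=3j^2/2$. Define $u$, $y$ and $z$ by

$$u=d|\rho|/dt,\qquad |\rho|+u^2=y^2=1+\varepsilon z .$$

On the section $\lambda=0$, $\dot\lambda>0$, $\rho>0$ we have $du\wedge d\rho=\varepsilon\,du\wedge dz$. We keep $(u,z)$ in a small fixed neighbourhood of the origin. An excursion then has three stages.

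1. While $\sqrt3\lambda<\rho$ we have $\ddot\lambda=0$, $\dot u=-1$ and $\dot\lambda=\sqrt3j+O(\varepsilon)$. This stage lasts $\varepsilon\rho/3+O(\varepsilon^2)$. Since $d(y^2)/dt=-u$, it changes $z$ by $-u(1-u^2)/3+O(\varepsilon)$ and $u$ by $O(\varepsilon)$.

2. While $\sqrt3\lambda>|\rho|$ we have $\ddot\lambda=-\sqrt3/2$, and $y$ is constant. By energy conservation $|\dot\lambda|=\sqrt3j+O(\varepsilon)$ at both ends, so the stage lasts $4j+O(\varepsilon)$. The variable $u$ falls at the rate $1/2$ and jumps by $2y$ whenever $\rho=0$. After $j$ jumps its change is $2j(y-1)+O(\varepsilon)=z+O(\varepsilon)$. It then lies between $-y$ and $y$, so there are exactly $j$ jumps.

3. The return to $\lambda=0$ changes $z$ as in the first stage.

Because $j$ is even, the excursion ends with $\rho>0$. The reflection $\lambda\to-\lambda$ brings it back to the section and defines a map $T_j$. All grooves and ridges are crossed transversally.

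Divide the first and third durations by $\varepsilon$ and subtract $4j$ from the second. Each is then a simple root of an equation analytic in $(u,z,\varepsilon)$. Hence $T_j$ is analytic in $(u,z,\varepsilon)$ up to $\varepsilon=0$, where it becomes

$$T_\infty:\quad u'=u+z-\tfrac13u(1-u^2),\qquad z'=u'-u-\tfrac13u'(1-u'^2).$$

This polynomial map preserves $du\wedge dz=du\wedge du'$, and its orbits satisfy

$$3(u_{i+1}+u_{i-1})=4u_i+2u_i^3.\qquad[2.3]$$

The origin is elliptic, with multipliers $(2\pm\sqrt{-5})/3$. These are not algebraic integers, so they are not roots of unity. For large $j$ the fixed point persists and gives $\gamma_j$. Any finite number of its Birkhoff coefficients are defined and converge, in the coordinates $(u,z)$, to those of $T_\infty$.

### IIC. Arithmetic of the limiting map

Over the 3-adic integers $\mathbb Z_3$, the coupling in [2.3] is small. The map then behaves like the $p$-adic horseshoes of [17].

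**Lemma 1.** *$T_\infty$ has finitely many points of each period, and none of their multipliers is a root of unity.*

*Proof.* For period $q$, [2.3] is a system of $q$ cubic equations whose leading terms $u_i^3$ have no common nonzero root. By Bézout's theorem it has $3^q$ solutions, counted with multiplicity. Modulo 3 it reads $u_i-u_i^3=0$, which has $3^q$ simple solutions. These lift by Hensel's lemma, so all solutions are simple. Thus 1 is not an eigenvalue of $DT_\infty^q$ at any fixed point of $T_\infty^q$. Now apply this to all multiples of $q$. ∎

Let $\alpha(I)$ be the rotation angle in the Birkhoff normal form of $T_\infty$. It is a formal power series in the action $I$.

**Lemma 2.** *We have $\alpha'(0)\ne0$, and there is no nonzero polynomial $P$ with $P(I,\alpha(I))=0$.*

*Proof.* In normal coordinates write $u=\sum_s a_se^{is\varphi}$ and $\mu=e^{i\alpha}$. Choose the origin of $\varphi$ so that $a_1=a_{-1}=a$. Equation [2.3] becomes

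$$\left(3\mu^s+3\mu^{-s}-4\right)a_s=2\sum_{s_1+s_2+s_3=s}a_{s_1}a_{s_2}a_{s_3}.$$

For $s\neq\pm1$ the factor on the left is invertible. The equations therefore determine all $a_s$ and $\mu+\mu^{-1}$ order by order in $a$. By uniqueness, $a_{-s}=a_s$ and the even harmonics vanish.

Put $a_s=ae_s$, $\tau=3a^2$ and $w=3(\mu+\mu^{-1})$. Then $e_{\pm1}=1$ and $e_s=O(\tau^{(|s|-1)/2})$. Let $\Sigma_s$ be the sum of $e_{s_1}e_{s_2}e_{s_3}$ over $s_1+s_2+s_3=s$. The quantity $Q_s=(3\mu)^s+(3/\mu)^s$ is an integer polynomial in $w$, congruent to $w^s$ modulo 3. The equations now read

$$w-4=\tfrac23\tau\,\Sigma_1,\qquad (Q_s-4\cdot3^{s-1})\,e_s=2\cdot3^{s-2}\tau\,\Sigma_s\quad(s\ge3).\qquad[2.4]$$

Induction on the power of $\tau$ gives

$$w\in4+\tau\mathbb Z_3[[\tau]],\qquad e_s\in3^{s-2}\tau\,\mathbb Z_3[[\tau]]\quad(s\ge3).$$

The only point to check is the division of $\Sigma_1$ by 3. Its terms with all indices $\pm1$ sum to 3. Those with exactly one larger index sum to $3e_3$. All others contain two factors divisible by 3. So $\Sigma_1\equiv3\pmod 9$, which closes the induction and gives $w\equiv4+2\tau\pmod3$.

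The series $3\mu$ is a root of $x^2-wx+9$. Embed $\mathbb Q(\sqrt{-5})$ in $\mathbb Q_3$ so that $3\mu(0)$ is a unit. Hensel's lemma gives $3\mu\in\mathbb Z_3[[\tau]]$ and $3\mu\equiv w\pmod3$. Hence

$$X=\mu/\mu(0)-1\equiv2\tau\pmod 3,$$

and consequently $\tau\in\mathbb Z_3[[X]]$.

The action is $\pm\frac1{2\pi}\oint u\,du'$. This gives

$$Y:=9iI=\pm3\tau\sum_{s>0}s(\mu^s-\mu^{-s})e_s^2 .$$

The term $s=1$ is integral, and a term with $s\ge3$ is divisible by $3^{s-3}$. Thus $Y\in\mathbb Z_3[[X]]$, with a nonzero linear term. Since $i(\alpha-\alpha(0))=\log(1+X)$, we get $\alpha'(0)\ne0$.

Suppose that $P(Y,\log(1+X))=0$ with $P\neq0$. Both series have coefficients in $\mathbb Q(\sqrt{-5})$, so we may take $P$ over that field. Dividing by a power of the logarithm, we may assume that $P(\cdot,0)\ne0$.

Both series converge in the 3-adic disc $|X|<1$. There the logarithm vanishes whenever $1+X$ is a root of unity whose order is a power of 3. So $P(Y(X),0)$ is a nonzero series with bounded coefficients in $\mathbb Q_3$ and infinitely many zeros in the disc. The Weierstrass preparation theorem forbids this. ∎

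### IID. Tori and horseshoes

We use the KAM theorem in its smooth form [7,18]; see [11] for maps.

*For each $r$ there is an integer $\beta$ with the following property. Let $T_0(\varphi,I)=(\varphi-S_0'(I),I)$, with $S_0$ analytic and $S_0''\ne0$ on a compact interval. Let $T$ be smooth and exact symplectic, and put $\delta=\|T-T_0\|_{C^\beta}$. If $\gamma$ and $\delta\gamma^{-\beta}$ are small, an exact symplectic change of coordinates gives $T$ the generating function*

$$\varphi I+S(I)+\varrho(\varphi,I).\qquad[2.5]$$

*The smooth function $\varrho$ vanishes to infinite order for $I$ in a closed set $\mathcal C$, which omits measure $O(\gamma)$. On $\mathcal C$,*

$$\operatorname{dist}(qS'(I),2\pi\mathbb Z)\ge\gamma/q^2\qquad(q\ge1).\qquad[2.6]$$

*The change of coordinates is within $O(\delta\gamma^{-\beta})$ of the identity in $C^r$, and $S'-S_0'$ obeys the same bound.*

Apply this to $T_j$, with $S_0$ its Birkhoff polynomial of a fixed order $N>3\beta$. Cut the remainder off outside $\eta/2\le I\le3\eta$ and take $\gamma=\eta^2$. Then $\delta\gamma^{-\beta}=O(\eta^{N-3\beta})$. For every small $\eta$ we obtain invariant circles filling most of $\eta\le I\le2\eta$. In particular $\gamma_j$ is stable. The circles sweep out the tori $\Lambda_I$.

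Fix the additive constant in $S$ so that

$$A=S-IS'$$

is the mean of $\int p\,dq$ per excursion on $\Lambda_I$. Fix that in $S_0$ so that $S_0(0)=A_j$, the value on $\gamma_j$. Then $S-S_0\to0$ in $C^r[\eta,2\eta]$ as $\eta\to0$. Define

$$\kappa=\frac{(AS'''+3IS''^2)^2}{AS''^3}.\qquad[2.7]$$

**Lemma 3.** *Given $d$, for all large even $j$ there is a compact interval $J$, meeting $\mathcal C$ in positive measure, on which:*

*(a) $A>0$, $S''\ne0$ and $\kappa'\ne0$;*

*(b) for some $\nu$, the functions $I^aS^{a'}$ with $a+a'\le d$ have linearly independent $\nu$-jets at every point.*

*Proof.* Let $S_\infty=-\int\alpha$. The derivative of an algebraic series is algebraic, so Lemma 2 shows that $S_\infty$ is transcendental. Hence it satisfies (b) at the origin for some $\nu$.

The series $S_\infty'''^2/S_\infty''^3$ is not constant. If it were, $|S_\infty''|^{-1/2}$ would be affine and $\alpha$ would be rational. So one of its derivatives, of some order $r_0\ge1$, is nonzero at the origin. Take $r=\nu+r_0+3$ in the KAM theorem. This fixes $N$ independently of $j$.

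By section IIB,

$$S_0(I)=A_j+\varepsilon\tilde S_j(I/\varepsilon),$$

where the coefficients of $\tilde S_j$ tend to those of $S_\infty$, and $A_j\to\infty$. Property (b) is open and is invariant under affine changes of $I$ and of $S$. Substitution in [2.7] shows that $\varepsilon\kappa/A_j$, computed from $S_0$ and expanded in $I/\varepsilon$, tends to $S_\infty'''^2/S_\infty''^3$ through order $r_0$.

For large $j$, then, $S_0$ satisfies (b), $A>0$, $S_0''\ne0$ and $\kappa^{(r_0)}\ne0$ at $I=0$. For small $\eta$ the same holds for $S$ on all of $[\eta,2\eta]$. There $\kappa'$ has finitely many zeros, and we choose $J$ to avoid them. ∎

It remains to find the horseshoe. The same KAM argument gives an annulus between two invariant circles of $T_\infty$, on which $T_\infty$ is a monotone twist map. Suppose that its topological entropy is zero. By Angenent's theorem [19] there is then an invariant circle for every rotation number between those of the two boundaries. By Birkhoff's theorem each is a Lipschitz graph.

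Choose a rational rotation number. By Lemma 1 its circle contains finitely many periodic points, so an arc between consecutive ones consists of orbits running from one end to the other. The ends cannot be elliptic, because an irrational rotation preserves no cone of secant directions of a Lipschitz graph. By Lemma 1 they are therefore saddles, and the arc is a saddle connection. Ushiki's theorem [20] states that an entire diffeomorphism of the plane has no saddle connection.

So the entropy is positive, and by Katok's theorem [21] $T_\infty$ has a horseshoe. Horseshoes persist under $C^1$-small perturbations, so $T_j$ has one for all large $j$. This proves (i).

## III. QUANTUM MECHANICAL STATES AND QUANTUM NUMBERS

From now on $d$ is an absolute constant, specified in section IIIB, and $j$, $J$ and $\sigma$ are fixed. We replace $\mathcal C$ by a compact part of positive measure in the interior of $J$.

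### IIIA. Torus states

We follow the monodromy method of [9,10], extended to the matrix conditions [2.2]. A dilation turns $H\psi=E\psi$ into

$$P_h\psi:=\left(-\tfrac12h^2\Delta+V-E_*\right)\psi=0,\qquad h^{-1}=\ell=(E/E_*)^{3/2}.$$

Folded into $\Omega$, the orbit $\gamma_j$ is a closed billiard orbit in a linear potential. It avoids the vertex and meets the walls transversally. The Hamiltonian vector field never vanishes, so the standard construction of reflected waves applies.

Take a function $f_0$ on the wall $\lambda=0$, microlocalized near the fixed point of $T_j$. It is the trace of an outgoing wave. Successive reflections produce one wave for each leg of the orbit. Each wave solves $P_hw=O(h^\infty)$, and each incident and reflected pair satisfies [2.2] up to $O(h^\infty)$. After a full period we obtain a new outgoing wave, whose trace we call $\mathcal Mf_0$. The operator $\mathcal M$ is an elliptic semiclassical Fourier integral operator associated with $T_j$.

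To leading order, a reflection multiplies the amplitude by $\sigma(r)$. Since $j$ is even, the product over a period is $\sigma_0=\sigma(\lambda\to-\lambda)$. This is a sign in the one-dimensional classes. In the two-dimensional classes it has the *distinct* eigenvalues $1$ and $-1$, which will let us decouple the components.

Quantize the coordinates of [2.5], so that $e^{in\varphi}$ lives on the circle $I=h(n+\frac12)$. For a constant vector $e$, the operator $\mathcal M$ then acts, up to $O(h^\infty)$, by

$$e\,e^{in\varphi}\longmapsto e^{i(S+\varrho)/h}\,\Gamma(\varphi,I;h)\,e\,e^{in\varphi},\qquad \Gamma\sim c(\varphi,I)\,\sigma_0+h\Gamma_1+\cdots .$$

The nonvanishing scalar $c$ has winding number zero in $\varphi$. Indeed the symbol of $\mathcal M$ is nonzero on the whole disc around the fixed point, and the windings of the conjugating operator and its inverse cancel.

Suppose that $\operatorname{dist}(I,\mathcal C)=O(h)$, so that $\varrho$ is negligible, and now write $\alpha=-S'(I)$. Expand a smooth amplitude $a(\varphi)$ in a Fourier series, and the phase in a Taylor series about $I$. This gives

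$$\mathcal M(ae^{in\varphi})\sim e^{iS/h}\Big(c\,\sigma_0\,a(\varphi-\alpha)+\sum_{i\ge1}h^iL_ia\Big)e^{in\varphi},$$

where the $L_i$ are differential operators followed by the shift, all smooth in $I$.

We seek an eigenfunction $a\sim e^{\theta}(e+ha_1+\cdots)$, with $\sigma_0e=\pm e$, and eigenvalue $e^{iS/h}(\zeta_0+h\zeta_1+\cdots)$. At order zero we need

$$\theta(\varphi)-\theta(\varphi-\alpha)=\log c-\overline{\log c},\qquad \zeta_0=\pm\exp\overline{\log c},$$

where the bar denotes the mean over $\varphi$. At order $i$ we need

$$\pm\sigma_0\,a_i(\varphi-\alpha)-a_i(\varphi)=(\zeta_i/\zeta_0)\,e+\text{known terms}.\qquad[3.1]$$

Along $e$, the choice of $\zeta_i$ removes the mean, and the divisors are $e^{-iq\alpha}-1$ with $q\ne0$. Along the other eigenvector they are $-(e^{-iq\alpha}+1)$. By [2.6], applied to $q$ and $2q$, all divisors are bounded below on $\mathcal C$ by a constant times $(1+|q|)^{-2}$.

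Multiply each Fourier coefficient by a smooth cutoff which equals one near $\mathcal C$ and vanishes where its divisor falls below half this bound. This gives solutions smooth on all of $J$, with errors vanishing to infinite order on $\mathcal C$. After Borel summation the eigenvalue is $e^{iG/h}$, where $G(I;h)$ is smooth up to $h=0$ and $G(I;0)=S(I)$.

By Green's formula, probability flux is conserved along each leg up to $O(h^\infty)$. It is also conserved at each reflection: [2.2] allows no net flux, and the incident and reflected waves do not interfere because their wavefront sets are disjoint. The outgoing flux is comparable to $\|f_0\|^2$. So the eigenvalue has modulus $1+O(h^\infty)$, and we may replace $G$ by its real part.

The waves close up when $G=2\pi mh$. With $g(x;h)=G(x+h/2;h)/2\pi$, this condition reads

$$m=\ell\,g(n/\ell\,;1/\ell).\qquad[3.2]$$

The derivative of the right side with respect to $\ell$ is $A/2\pi+O(1/\ell)>0$. So [3.2] has a smooth solution $\ell=F(k)$, with $k=(m,n)$. We set

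$$E_k=E_*F(k)^{2/3}.\qquad[3.3]$$

Call $k\in\mathbb Z^2$ *admissible* if $\operatorname{dist}(n/F(k),\mathcal C)\le C_0/F(k)$, where $C_0$ is a large constant. For such $k$, add the waves, correct the boundary values by $O(h^\infty)$, extend by symmetry and normalize. The result is a state $U_k$ with

$$\|(H-E_k)U_k\|=O(E_k^{-\infty}).$$

When $n/F(k)\to I$, the state $U_k$ concentrates on $\Lambda_I$. The walls carry no limiting mass, since the waves cross them transversally.

Let $s=S/2\pi$, and let $f$ be the function homogeneous of degree one with $f(s(x),x)=1$. On compact sets,

$$R^{-1}F(Rp)=f(p)+O(1/R)\qquad[3.4]$$

with all derivatives.

Let $\mathcal C'\subset\mathcal C$ be compact. Every point $\ell(s(x),x)$ with $x\in\mathcal C'$ and $\ell$ large lies within unit distance of an admissible label. Comparing areas, at least

$$c_0|\mathcal C'|R^2\qquad[3.5]$$

admissible labels have $R\le F(k)\le2R$ and $n/F(k)$ within $O(1/R)$ of $\mathcal C'$. Here $R$ is large and $c_0>0$ does not depend on $\mathcal C'$.

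### IIIB. Separation of the levels

**Lemma 4.** *For a sufficiently large constant $L$, there are $O(R^{2-1/200})$ pairs of distinct admissible labels with*

$$R\le F(k)\le2R,\qquad|F(k)-F(k')|\le R^{-L}.$$

*Proof.* Call such a pair $Z=(k,k')\in\mathbb Z^4$ a solution, and put $D=R^{1/100}$. The gradient of $f$ is $(2\pi,-S')/A$. So [2.6] and [3.4] give, for admissible $k$ and $v\in\mathbb Z^2\setminus\{0\}$,

$$|dF(k)v|\ge c_1|v|^{-2}-C|v|/R.\qquad[3.6]$$

**Step 1: the solutions lie on few algebraic hypersurfaces.** Give a solution the parameters $t=F(k)/R$, $x=n/F(k)$ and $x'=n'/F(k)$. By [3.2],

$$Z/R=\Psi_R(t,x,x')+O(R^{-L-1}),\qquad \Psi_R=t\,\big(g(x;h),\,x,\,g(x';h),\,x'\big),$$

where $h=1/(Rt)$. Divide the parameter domain into cubes of side $\xi=R^{-1/200}$.

There are $M=\binom{d+4}4$ monomials of degree at most $d$ in four variables. Evaluate them at $M$ solutions in one cube. The determinant of this matrix is an integer. By Taylor expansion in the three parameters, as in [16], it is

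$$O\big(R^{dM}(\xi^{K}+R^{-L})\big).$$

Here $K$ is the sum of the degrees of the $M$ lowest monomials in three variables, so $K$ is at least a constant times $M^{4/3}$. Fix $d$ so large that $K>200\,dM$, and take $L>dM$.

For large $R$ every such determinant vanishes. Hence all solutions in the cube satisfy one equation $P(Z/R)=0$, where $P$ has degree at most $d$ and its largest coefficient has modulus one.

**Step 2: the solutions occupy few small cubes.** The limit of $P\circ\Psi_R$ is

$$\sum_i t^iP_i\big(s(x),x,s(x'),x'\big),$$

where the $P_i$ are the homogeneous parts of $P$. Apply Lemma 3(b) in $x$ and in $x'$. It shows that the derivatives of order at most $\nu'=d+2\nu$ cannot all vanish at one point. By compactness, for large $R$ one such derivative of $p=P\circ\Psi_R$ exceeds a fixed constant in modulus at every point, uniformly in $P$.

Divide the cube into subcubes of side $D/R$. On each of them, Taylor's formula gives $\max|p|\ge c_2(D/R)^{\nu'}$. This exceeds $5R^{-L}$ if $L>\nu'$. At a solution, on the other hand, $|p|\le R^{-L}$.

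On the whole cube, $p$ differs by at most $R^{-L}$ from its Taylor polynomial $\tilde p$ of degree $200L$. So each subcube containing a solution meets one of the algebraic surfaces $\tilde p=\pm3R^{-L}$.

A real algebraic surface of bounded degree meets $O((\xi R/D)^2)$ of the subcubes, by the bound on the volume of its tubular neighbourhood [22]. There are $O(\xi^{-3})$ cubes. The total number of occupied subcubes is therefore

$$O(R^{2+1/200}D^{-2}).\qquad[3.7]$$

**Step 3: each subcube contains $O(D)$ solutions.** Fix one solution $Z=(k,k')$ in the subcube. The others are $Z+w$ with $|w|=O(D)$. Put $\Phi(k,k')=F(k)-F(k')$. Its derivatives of order $i$ are $O(R^{1-i})$, so

$$d\Phi(Z)w=O(D^2/R).$$

If the vectors $w$ span at most a line, there are $O(D)$ of them.

Suppose that three of them are independent. Some integer combination of the three, with coefficients $O(D^2)$, has the form $(v,0)$ with $v\ne0$. Then $|v|=O(D^3)$ and $dF(k)v=O(D^4/R)$. This contradicts [3.6].

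Finally, suppose that they span a plane $\Pi$ and number more than $CD$, with $C$ large. Parametrize $\Pi$ by the two coordinates with the largest minor. A nonzero cubic polynomial has only $O(D)$ integer zeros in a square of side $O(D)$. So ten of our points give a nonzero integer determinant for interpolation by cubics.

At these ten points the cubic Taylor polynomial of $\Phi$ on $Z+\Pi$ is $O(D^4/R^3)$. The minors of the interpolation matrix are $O(D^{20})$. By Cramer's rule the coefficients of the polynomial are $O(D^{24}/R^3)$.

Write $p_1=k/R$, $p_2=k'/R$ and $\epsilon=D^{24}/R$. By [3.4], every unit vector $(v_1,v_2)\in\Pi$ satisfies

$$d^if(p_1)[v_1^i]-d^if(p_2)[v_2^i]=O(\epsilon),\qquad i=0,1,2,3.\qquad[3.8]$$

Choose this vector so that $df(p_1)v_1=0$. After changing $v_2$ by $O(\epsilon)$, we also have $df(p_2)v_2=0$. Both vectors are now tangent to level curves of $f$. These curves have nonzero curvature, so the case $i=2$ shows that neither vector is small.

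Differentiate $f(s(x),x)=1$ twice and three times, and use Euler's identity. For the tangent $v=(s',1)$ this gives

$$d^2f[v^2]=-\frac{S''}{A},\qquad d^3f[v^3]=-\frac{AS'''+3xS''^2}{A^2}.$$

By homogeneity, any nonzero tangent vector $v$ at any point on the ray through $(s(x),x)$ therefore satisfies

$$f\,\frac{(d^3f[v^3])^2}{(d^2f[v^2])^3}=-\kappa(x).$$

So [3.8] shows that the values of $\kappa$ on the rays through $p_1$ and $p_2$ differ by $O(\epsilon)$. Since $\kappa'\ne0$, the rays themselves differ by $O(\epsilon)$. The case $i=0$ then gives $p_1-p_2=O(\epsilon)$, that is, $|k-k'|=O(D^{24})$.

It follows that $dF(k)(k'-k)=O(D^{48}/R)$. As $k'\ne k$ and $D^{96}=o(R)$, this again contradicts [3.6].

Thus each subcube contains $O(D)$ solutions. Multiplying by [3.7] proves the lemma. ∎

## IV. PROBABILITY DISTRIBUTIONS

We pass to exact eigenstates by the counting argument of Gomes and Hassell [14], with Lemma 4 in place of their variation of a parameter.

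Consider the admissible labels with $R\le F(k)\le2R$, and discard those counted in Lemma 4. By [3.5], at least $c_3R^2$ remain, for a constant $c_3>0$. Their windows

$$|\ell-F(k)|<\tfrac12R^{-L}$$

are disjoint. Since $V$ grows linearly, Weyl's bound allows at most $C_1R^2$ eigenstates with $\ell\le3R$. So at most $C_1R^2/B$ windows contain more than $B$ eigenstates. For $B>2C_1/c_3$, at least half of the windows contain at most $B$.

By the spectral theorem, the component of $U_k$ outside its window is $O(R^{-\infty})$. A window with at most $B$ eigenstates therefore contains one with

$$|\langle\psi,U_k\rangle|^2\ge b:=\frac1{2B}.\qquad[4.1]$$

Different windows give different eigenstates. Hence, for every large $R$, at least $c_3R^2/2$ of the at most $C_1R^2$ eigenstates with $\ell\le3R$ satisfy [4.1]. Their energies follow from

$$|E-E_k|\,|\langle\psi,U_k\rangle|\le\|(H-E_k)U_k\|.$$

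This proves (ii).

Now take a sequence of these eigenstates with a limit distribution, and pass to a subsequence along which $n/F(k)\to I\in\mathcal C$. Let $\chi$ be a smooth, compactly supported cutoff in phase space, with $0\le\chi\le1$ and $\chi=1$ near $\Lambda_I$. Its Weyl quantization $\hat\chi$ satisfies $\hat\chi U_k=U_k+o(1)$. Therefore

$$\sqrt b\le|\langle\psi,U_k\rangle|\le\|\hat\chi\psi\|+o(1).$$

Shrinking the support of $\chi$ shows that the limit gives mass at least $b$ to $\Lambda_I$.

The torus has microcanonical measure zero. Any subsequence of density one contains infinitely many of our eigenstates, so the class is not quantum ergodic.

Finally, let $\mathcal C_B$ be the closed set of limits of $n/F(k)$ along retained labels whose windows contain at most $B$ eigenstates. Each torus labelled by $\mathcal C_B$ receives mass at least $1/(2B)$ from some limit distribution.

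Let $\mathcal C'$ be a compact subset of $\mathcal C\setminus\mathcal C_B$. For large $R$, each label counted in [3.5] either is discarded or has more than $B$ eigenstates in its window. Thus

$$c_0|\mathcal C'|R^2\le C_1R^2/B+o(R^2),$$

and so $|\mathcal C\setminus\mathcal C_B|=O(1/B)$. Letting $B\to\infty$ completes the proof of (iii). ∎

## V. CONCLUSION AND OPEN ISSUES

The correspondence with regular orbits, observed in [1] among 48 states of one class, holds in the sense of [4.1] for a positive fraction of the infinite spectrum in all six classes. It is carried by quark–diquark tori which lie next to provably chaotic orbits.

The results are asymptotic. We have not computed the threshold for $j$ or the overlap $b$, and we add no digits to the table of [1]. We do not know whether the overlap tends to one, since that would require separating the torus levels from all other levels. Nor do we show that the chaotic orbits have positive measure.

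The whispering gallery states would be covered by the argument of Lemma 4 if the conditions of Lemma 3 were verified for their normal form. The states in the chaotic band need other methods.
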